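\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{claimproof}{\begin{proof}[Proof of the claim]\renewcommand{\qedsymbol}{$\lhd$}}{\end{proof}}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\oper}[1]{\mathtt{#1}}
\newcommand{\subpoly}{2^{\Oh(\sqrt{\log n\log\log n})}}

\title{Dynamic data structures for Planarization\\ and all minor-closed properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every minor-closed graph class $\Cc$, we give a randomized data structure that maintains whether a fully dynamic $n$-vertex graph belongs to $\Cc$. Edge insertions and deletions are unrestricted, the answers are always correct, and the expected amortized update time is $\subpoly$. In particular, {\sc Planarization} can be maintained in time $f(k)\cdot n^{o(1)}$ per update. On graphs excluding a fixed minor, the data structure also answers {\sc Disjoint Paths} queries with a fixed number of terminal pairs, within the same time bound.
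\end{abstract}

\section{Introduction}

A {\em parameterized dynamic data structure} keeps the answer to a parameterized problem up to date while the instance changes. The usual goal is an update time of $f(k)\cdot n^{o(1)}$, where $k$ is the parameter and $n$ is the size of the instance. Iwata and Oka~\cite{IO14} and Alman, Mnich, and Vassilevska Williams~\cite{AMW20} reached this goal for several basic problems, including {\sc Vertex Cover} and {\sc Feedback Vertex Set}. Later work showed how to maintain decompositions of graphs of bounded treedepth~\cite{Chen21} and treewidth~\cite{KMNPS23,Kor25}, as well as linear kernels for many problems on sparse graphs~\cite{BHJK25}.

Majewski, Pilipczuk, and Zych-Pawlewicz~\cite{MPZ24} gave such a data structure for {\sc Split Completion}, and proposed a broader study of dynamic graph modification problems. The first problem on their list is {\sc Planarization}: can the graph be made planar by deleting at most $k$ vertices? Statically, it is solvable in time $2^{\Oh(k\log k)}\cdot n$~\cite{JLS14}. Korhonen et al.~\cite{KMNPS23} raised a related question. They asked whether algorithms based on the irrelevant vertex technique can be made dynamic, and suggested {\sc Disjoint Paths} on planar graphs as a test case.

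For fixed $k$, the yes-instances of {\sc Planarization} form a minor-closed class. So the general problem is to maintain membership in an arbitrary minor-closed class $\Cc$. By the Graph Minor Theorem~\cite{RS20}, this amounts to testing for finitely many fixed minors. The static running time of minor testing went from cubic~\cite{RS13} to quadratic~\cite{KKR12} and then to almost linear~\cite{KPS24}. In the dynamic setting, two cases are well understood. If $\Cc$ has bounded treewidth, then dynamic treewidth applies~\cite{KMNPS23,Kor25}. If $\Cc$ is the class of planar graphs, then the update times $\Oh(n^{2/3})$~\cite{GIS99} and $\Oh(\sqrt n)$~\cite{EGIS96} were improved to amortized $\Oh(\log^3 n)$ by Holm and Rotenberg~\cite{HR20}. We are not aware of an earlier subpolynomial bound even for toroidal graphs, or for {\sc Planarization} with $k=1$.

\subparagraph*{Our contribution.} We obtain subpolynomial update time for every minor-closed class. A class is {\em proper} if it does not contain all graphs.

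\newcommand{\maintext}{Let $\Cc$ be a proper minor-closed class. There is a randomized data structure that maintains whether an $n$-vertex graph $G$, subject to arbitrary edge insertions and deletions, belongs to $\Cc$. Starting from the edgeless graph, the initialization and any $N$ updates take expected total time
\[(n+N)\cdot \subpoly,\]
where the hidden constant depends only on $\Cc$. The answers are always correct.}

\begin{theorem}\label{thm:main}
\maintext
\end{theorem}
\newtheorem*{mainthm}{Theorem~\ref{thm:main}}

We have $c\sqrt{\log n\log\log n}\le \sqrt{\log n}\,\log\log n$ unless $n$ is bounded in terms of $c$. Hence the dependence on the class can be moved into a multiplicative factor, and we get the following.

\begin{corollary}
{\sc Planarization}, and more generally vertex deletion to any fixed minor-closed class, can be maintained in expected amortized time $f(k)\cdot 2^{\sqrt{\log n}\,\log\log n}$ per update, for some function~$f$.
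\end{corollary}

Theorem~\ref{thm:main} also covers containment of any fixed minor, embeddability in any fixed surface, and linkless embeddability. The same proof settles the test case of~\cite{KMNPS23}, for all minor-free graphs.

\begin{theorem}\label{thm:paths}
For every fixed $k$, the data structure of Theorem~\ref{thm:main} can be extended by the following query, available whenever $G\in\Cc$: given distinct vertices $s_1,t_1,\ldots,s_k,t_k$, decide whether $G$ has vertex-disjoint paths joining $s_i$ with $t_i$ for $i=1,\ldots,k$. The time bound is the same, with $N$ counting updates and queries, and with the hidden constant depending on $\Cc$ and $k$.
\end{theorem}

The answers do not depend on the random choices. Therefore both theorems hold also when each operation is chosen after seeing the previous answers.

\subparagraph*{Overview.} By postponing insertions, as in~\cite{EGIS96,Chen21}, we may assume that $G$ always excludes a fixed clique minor (Section~\ref{sec:promise}). We divide $G$ into pieces with at most $r$ edges and few boundary vertices, which we call terminals. Each piece is replaced by an equivalent graph, its {\em kernel}, of size linear in the number of terminals. This shrinks $G$ by a factor of $r^{\Omega(1)}$, and we repeat the construction on the result (Section~\ref{sec:hierarchy}). The scheme follows separator-based sparsification~\cite{GIS99,EGIS96} and hierarchies of vertex sparsifiers~\cite{CGHPS20}. For minor containment, the existence of linear-size equivalent graphs was proved by Baste, Sau, and Thilikos~\cite{BST23}.

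The difficulty is that an update creates new terminals. Recomputing the affected kernel would send $r^{\Omega(1)}$ updates to the next level, and would lead to polynomial update time. Our main technical result is that the kernel can be repaired with $\Oh(\log^3 r)$ edge changes per new terminal, amortized and in expectation.

This rests on a randomized separator lemma (Section~\ref{sec:separator}). Given a minor-free graph with $t$ terminals and a number $s$, we delete irrelevant edges so that the rest has a balanced separator of size $\Oh(s+t/s)$. The irrelevance of these edges depends only on a certain set of vertices, and each fixed vertex lies in this set with probability at most $2/s$. Thus a new terminal rarely invalidates the separator. Recursive separation with occasional rebuilding then gives the dynamic kernel (Section~\ref{sec:kernel}).

To prove the separator lemma, we draw the central part of the graph on a surface (Section~\ref{sec:layout}). We then choose two bands of distance layers at random, in the spirit of Lipton and Tarjan~\cite{LT79} and Baker~\cite{Baker94}. These bands may contain many vertices, so we cannot simply delete them. Instead, we thin them out until few disjoint paths cross them. This step (Section~\ref{sec:thinning}) uses the linkage combing theorem of Golovach, Stamoulis, and Thilikos~\cite{GST23}, together with their idea of exchanging the inner part of a combed solution for a stored one~\cite{GST23b}.

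\section{Preliminaries}

We fix integers $h\ge5$ and $k\ge 2h^2$. Until Section~\ref{sec:promise}, all constants may depend on $h$ and $k$. This includes those in the $\Oh(\cdot)$ notation and the exponents of polynomial running times.

\subparagraph*{Graphs.} Graphs are finite and simple, and $\|G\|$ is the number of edges of $G$. Disjoint paths are vertex-disjoint. An $X$--$Y$ path meets $X$ only in its first vertex and $Y$ only in its last. The graphs stored by our data structures are identified with their edge sets, so isolated vertices are discarded.

\subparagraph*{Patterns.} A {\em pattern} is a pair $(H,R)$, where $H$ is a graph with at most $k$ vertices, none of them isolated, and $R\subseteq V(H)$ is a set of {\em roots}. A {\em model} of $(H,R)$ in $G$ is a subgraph of $G$ that is a subdivision of $H$ in which every root represents itself. The vertices representing $V(H)$ are its {\em branch vertices}. We say that $G$ {\em contains} the pattern if there is a model.

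Let $F$ be a graph without isolated vertices such that $4\|F\|\le k$. Then $F$ is a minor of $G$ if and only if $G$ contains a pattern $(H,\emptyset)$ such that $F$ is a minor of $H$. To see this, take a minimal minor model of $F$. Keep the ends of the edges between branch sets and the vertices of degree at least three, and suppress all other vertices. In particular, the patterns contained in $G$ determine whether $G$ is $K_h$-minor-free.

Let $T$ be a set of vertices, called {\em terminals}. We write $P\equiv_T P'$ if for every graph $X$ and every pattern $(H,R)$, the graph $P\cup X$ contains $(H,R)$ if and only if $P'\cup X$ does. Here the vertices of $P$ and $P'$ outside $T$ are first renamed so that they are not in $V(X)\cup R$. This is an equivalence relation, and the definition immediately gives the following replacement rule:
\begin{equation}\label{eq:replace}
P\equiv_T P'\quad\text{and}\quad (V(Q)\cup S)\cap V(P\cup P')\subseteq T\qquad\text{imply}\qquad P\cup Q\equiv_S P'\cup Q.
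\end{equation}

\subparagraph*{Folios.} A {\em trace} over $T$ is a graph $J$ without isolated vertices that has at most $k$ vertices outside $T$, taken up to renaming these vertices. A {\em realization} of $J$ in $P$ is a subdivision of $J$ in $P$ in which the vertices of $V(J)\cap T$ represent themselves, and which contains no other vertex of $T$. The {\em folio} of $(P,T)$ is the set of traces realized in $P$. If $|T|=\Oh(1)$, then there are $\Oh(1)$ traces. In this case we can compute the folio, with one realization of each trace, in polynomial time: try all positions of the vertices of $J$ and use the {\sc Disjoint Paths} algorithm of~\cite{RS13}. Containment of a pattern is tested in the same way.

We will use the following standard {\em exchange argument}. Let $\Theta$ be a model of $(H,R)$ in $P\cup X$, where $(V(X)\cup R)\cap V(P)\subseteq T$. Suppress all vertices of $\Theta$ other than branch vertices and terminals. The result is a subdivision of $H$, so it is simple. Each of its edges comes from a path that has either all or none of its edges in $P$. The edges of the first kind form a trace $J$, realized by $\Theta\cap P$. If we replace $\Theta\cap P$ by any realization of $J$ that meets $V(X)\cup R$ only in $T$, we again get a model of $(H,R)$.

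Hence graphs with the same folio over $T$ are $\equiv_T$-equivalent. Choosing a smallest graph for each folio gives the next fact. A {\em fresh} vertex is one whose name is used nowhere else.

\begin{fact}\label{fact:rep}
Given $P$ and $T$ with $|T|=\Oh(1)$, one can compute in polynomial time a graph $K\equiv_T P$ with $\Oh(1)$ edges, each vertex of which is fresh or belongs to $T\cap V(P)$.
\end{fact}

\subparagraph*{Irrelevant edges.} Let $\Omega\subseteq V(P)$, and let $\Gamma$ be a set of edges of $P$ with both ends in $\Omega$. We say that $\Omega$ {\em shields} $\Gamma$ in $P$ if the following holds for every graph $G$ that has the same edges incident with $\Omega$ as $P$: each pattern that is contained in $G$ and has no root in $\Omega$ is also contained in $G-\Gamma$. The following properties are immediate.
\begin{itemize}
\item[(S1)] Shielding is preserved if we enlarge $\Omega$, or delete from $P$ an edge with no end in $\Omega$.
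\item[(S2)] If $\Omega$ shields $\Gamma$ in $P$ and $\Omega'$ shields $\Gamma'$ in $P-\Gamma$, then $\Omega\cup\Omega'$ shields $\Gamma\cup\Gamma'$ in $P$.
\item[(S3)] If $\Omega$ shields $\Gamma$ in $P$ and $\Omega\cap T=\emptyset$, then $P\equiv_T P-\Gamma$.
\end{itemize}

\subparagraph*{Minor-free graphs.} We rely on four known results. The first is the structure theorem of Robertson and Seymour~\cite{RS16}, in the form given by Diestel et al.~\cite[Theorem~4]{DKMW12}. For the algorithm, see~\cite{KW11,GKR13} and also~\cite{GSW25}. All surfaces are connected and closed.

\begin{fact}\label{fact:structure}
There is a constant $\alpha$ such that every $K_h$-minor-free graph has a rooted tree decomposition with the following property. For each bag $V_z$ there is $A\subseteq V_z$ with $|A|\le\alpha$ such that the torso of $V_z$ minus $A$ is the union of a graph $G_0$ and at most $\alpha$ pairwise disjoint graphs, called vortices, where:
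\begin{itemize}
\item $G_0$ is embedded in a surface of Euler genus at most $\alpha$.
\item Each vortex has a disc in the surface, whose interior avoids $G_0$ and the other discs. The boundary of the disc meets $G_0$ exactly in the vertices shared by $G_0$ and the vortex, called society vertices. The vortex has a path decomposition with bags $X_w\ni w$ of size at most $\alpha$, indexed by its society vertices $w$ in their order around the disc.
\item $A$ contains the intersection of $V_z$ with the parent bag. For each child bag $V_{z'}$, the set $(V_z\cap V_{z'})\setminus A$ is contained in a bag $X_w$, or in the vertex set of a $K_1$, a $K_2$, or a face-bounding triangle of $G_0$.
\end{itemize}
All these objects can be computed in polynomial time.
\end{fact}

A {\em linkage} is a family of disjoint paths. Let $C_1,\ldots,C_j$ be disjoint nested cycles, with $C_1$ outermost. {\em Rails} for these cycles are disjoint $C_1$--$C_j$ paths, each of which meets every $C_i$ in a path, possibly a single vertex.

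\begin{fact}[Linkage combing~\cite{GST23}]\label{fact:comb}
For every $\kappa$ there are $p,q\ge3$ with the following property. Let $G$ be the union of a graph drawn in a closed annulus bounded by its cycles $C_1$ and $C_{2p+1}$, and of two disjoint graphs that meet the first one only in $C_1$ and only in $C_{2p+1}$, respectively. Suppose that the annulus contains disjoint nested cycles $C_1,\ldots,C_{2p+1}$ with $q$ rails. Then for every linkage in $G$ with at most $\kappa$ paths and no end in the annulus, there is a linkage in $G$ with the same pairs of ends whose intersection with $C_{p+1}$ is contained in the rails.
\end{fact}

We use this in an {\em edge form}: if the annulus has cycles $C_1,\ldots,C_{2p}$, then we may require that, among the edges leaving $C_p$ on its inner side, the new linkage uses only edges of rails. To derive it, draw a closed curve just inside $C_p$. Turn the curve into a cycle by placing a new vertex at each crossing with an edge, and another between every two consecutive crossings. Apply Fact~\ref{fact:comb} with this cycle in the middle. The rails meet it in pairwise nonadjacent vertices, so the resulting linkage uses no edge of the new cycle and crosses it only along rails.

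The next fact is the tree--cotree construction; see~\cite{Epp03,DMW17}. A {\em root path} in a rooted tree is a path that starts at the root.

\begin{fact}\label{fact:cotree}
Let $M$ be a triangulation of a surface $\Sigma$ of Euler genus $g$, with nonnegative vertex weights and a rooted spanning tree. In polynomial time one can find $\Oh(g+1)$ root paths whose vertices form a set $\Lambda_0$ such that:
\begin{itemize}
\item every component of $M-\Lambda_0$ has at most half of the total weight; and
\item $M[\Lambda_0]$ has a connected subgraph $\Xi$ for which $\Sigma\setminus\Xi$ is homeomorphic to the plane. (If $\Sigma$ is the sphere, then $\Xi$ is a single vertex.)
\end{itemize}
\end{fact}

\begin{fact}[\cite{RW09}]\label{fact:rw}
Given an $n$-vertex $K_h$-minor-free graph with nonnegative vertex weights, one can find in linear time a separation $(X,Y)$ of order $\Oh(n^{2/3})$ such that $X\setminus Y$ and $Y\setminus X$ each have at most $2/3$ of the total weight.
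\end{fact}

\subparagraph*{Computation model.} We work on a word RAM with access to random numbers. Sets and dictionaries are balanced search trees. To maintain a union of graphs, we count for each edge how many of the graphs contain it. The {\em recourse} of an operation is the number of edges it inserts into or deletes from the maintained output graph.

\section{Laying out the graph on a surface}\label{sec:layout}

In this section we turn one bag of Fact~\ref{fact:structure} into an embedded graph. Away from the vortices, its paths will correspond to paths of the original graph.

A {\em layout} of a graph $P$ consists of a set $A\subseteq V(P)$ of {\em apices}, a graph $D$ embedded in a surface $\Sigma$, and a partition $(W_x)_{x\in V(D)}$ of $V(P)\setminus A$ into possibly empty sets. The vertices of $D$ are called {\em nodes}. Each node is a {\em hub}, a {\em plain node}, or a {\em flap}. A node is {\em regular} if it is neither a hub nor adjacent to one. We require the following.
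\begin{itemize}
\item[(L1)] Each plain node $x$ is a vertex of $P$, and $x\in W_x$. If $x$ is also regular, then $W_x=\{x\}$.
\item[(L2)] Each flap $x$ has at most three neighbors, all plain. The set $W_x$ is nonempty, and the neighborhood in $P-A$ of every component of $P[W_x]$ is exactly $N_D(x)$.
\item[(L3)] A regular node $x$ is adjacent to a node $y\ne x$ if and only if $P$ has an edge between $W_x$ and $W_y$.
\end{itemize}
For a set of nodes $Z$, or a subset $Z$ of the surface, let $W(Z)$ be the union of the sets $W_x$ over the nodes $x$ in $Z$. For a set $\Phi$ of edges between regular nodes, let $\widehat\Phi$ consist of all edges of $P$ between $W_x$ and $W_y$ with $xy\in\Phi$. Replacing $D$ by $D-\Phi$ gives a layout of $P-\widehat\Phi$.

\begin{lemma}\label{lem:layout}
Given a $K_h$-minor-free graph $P$ and a set $T\subseteq V(P)$ of $t\ge1$ terminals, one can compute in polynomial time a layout of $P$ with $\Oh(1)$ apices, $\Oh(1)$ hubs, and Euler genus $\Oh(1)$, together with a set $\beta(x)\subseteq V(P)$ of size $\Oh(1)$ for each node $x$, such that the following holds. Let $\Phi$ be any set of edges between regular nodes, let $Z$ be any set of nodes, and let $Y=A\cup\bigcup_{x\in Z}\beta(x)$. Then every component of $P-\widehat\Phi-Y$ either has at most $t/2$ terminals, or is contained in $W(C)$ for a component $C$ of $D-\Phi-Z$.
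\end{lemma}

\begin{proof}
Apply Fact~\ref{fact:structure}. Let $V_z$ be a deepest bag such that the bags in its subtree together contain more than $t/2$ terminals. We call the components of $P-V_z$ {\em side components}. Each of them has at most $t/2$ terminals.

Take $A$, $G_0$, and the vortices of $V_z$. Move all vertices of vortices with at most three society vertices to $A$. This adds $\Oh(1)$ apices and ensures that no triangular face contains the disc of a vortex. The neighborhood in $P-A$ of a side component is now empty, or contained in a vortex bag, or equal to the vertex set of a $K_1$, a $K_2$, or a face-bounding triangle of $G_0$. We build $D$ as follows.
\begin{itemize}
\item The plain nodes are the vertices of $G_0$, and we keep those edges of $G_0$ that are edges of $P$. Put each plain node $x$ in $W_x$. Let $\beta(x)=X_x$ if $x$ is a society vertex, and $\beta(x)=\{x\}$ otherwise.
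\item In the disc of each vortex, draw a hub adjacent to all its society vertices. Also join consecutive society vertices, unless they are already adjacent. For a hub $x$, both $W_x$ and $\beta(x)$ are empty. Put each vortex vertex $v\notin V(G_0)$ in one set $W_w$ with $v\in X_w$.
\item Consider a side component with neighborhood $N$ in $P-A$. If $N\subseteq X_w$ for some $w$, put the component in one such $W_w$. Otherwise put it in $W_x$, where $x$ is a flap with $N_D(x)=\beta(x)=N$. We create only one flap for each set $N$. It is drawn in the triangular face if $|N|=3$, alongside the edge of $G_0$ if $|N|=2$, next to the vertex if $|N|=1$, and anywhere if $N=\emptyset$.
\end{itemize}
Properties (L1)--(L3) hold by construction.

Now fix $\Phi$ and $Z$. For $v\in V_z\setminus Y$, let $I_v$ be the set of plain nodes $x$ with $v\in\beta(x)$. This set is either $\{v\}$ or a set of consecutive society vertices. It avoids $Z$, and it contains the node $x$ with $v\in W_x$. Hence $I_v$ lies in a single component $C_v$ of $D-\Phi-Z$.

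Suppose $u,v\in V_z\setminus Y$ are adjacent in $P-\widehat\Phi$. Then $uv$ is an edge of $D-\Phi$, or it is a vortex edge and $I_u\cap I_v\ne\emptyset$. In both cases $C_u=C_v$. Next, consider a side component contained in $W_x$. If $x\in Z$, then it is a whole component of $P-\widehat\Phi-Y$, and it has at most $t/2$ terminals. If $x\notin Z$, then for each of its neighbors $v$ in $P-\widehat\Phi-Y$ we have $x\in I_v$ or $xv\in E(D-\Phi)$, so $x\in C_v$. The lemma follows.
\end{proof}

From now on we increase $\alpha$ so that it bounds the number of apices in Lemma~\ref{lem:layout}.

\section{Thinning out a disc}\label{sec:thinning}

A {\em nest} in a layout is a sequence of disjoint cycles $C_1,\ldots,C_\lambda$ of $D$ bounding closed discs $\Delta_1\supset\cdots\supset\Delta_\lambda$ such that:
\begin{itemize}
\item[(N1)] all nodes in $\Delta_1$ are regular; and
\item[(N2)] for $i\ge2$, no path of $D$ has two distinct ends on $C_i$ and is otherwise drawn in the open annulus between $C_{i-1}$ and $C_i$.
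\end{itemize}
An {\em inward edge} of $C_i$ has one end on $C_i$ and the other in the interior of $\Delta_i$. We show that a long nest can be made to have a bottleneck of constant size.

\begin{lemma}\label{lem:thin}
There are constants $\lambda$ and $q$ with the following property. Given a layout of $P$ with at most $\alpha$ apices and a nest $C_1,\ldots,C_\lambda$, one can find in polynomial time a set $\Phi$ of inward edges of one of the cycles such that $W(\Delta_1)$ shields $\widehat\Phi$ in $P$, and $D-\Phi$ has at most $q$ disjoint $C_1$--$C_\lambda$ paths.
\end{lemma}

\begin{proof}
Let $\kappa=(k+\alpha)(k+1)$, and take $p,q$ from Fact~\ref{fact:comb}. Let $\nu$ be the number of traces over a set of $2q+\alpha$ terminals, and put
\[
\kappa'=(\kappa+1)\cdot\nu\cdot(k+2q+\alpha)^2,\qquad \lambda=2p\,(\kappa+\kappa'+2).
\]
If $D$ has fewer than $q$ disjoint $C_1$--$C_\lambda$ paths, we return $\Phi=\emptyset$. Otherwise we use minimum-cost flow to find $q$ such paths with as few edges outside $C_1\cup\cdots\cup C_\lambda$ as possible.

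\begin{claim}
These paths are rails for $C_1,\ldots,C_\lambda$.
\end{claim}
\begin{claimproof}
A {\em bump} at $C_i$ is a subpath of one of the paths that has distinct ends on $C_i$ and no other vertex or edge on $C_i$. It is {\em inner} or {\em outer} according to the side of $C_i$ on which it lies. We have to show that there are no bumps. By definition, there are none at $C_1$ or $C_\lambda$.

By (N2), an outer bump at $C_i$ meets $C_{i-1}$. Its path starts on $C_1$, so it also meets $C_{i-1}$ before the bump. Between these two visits it meets $C_i$. Hence an outer bump at $C_i$ implies an inner bump at $C_{i-1}$, and it suffices to exclude inner bumps.

Let $i$ be the smallest index with an inner bump. Then there is no outer bump at $C_i$. An inner bump at $C_i$ avoids $\Delta_\lambda$ and splits $\Delta_i$ into two discs. The one not containing $\Delta_\lambda$ is its {\em pocket}. Choose an inner bump $B$ at $C_i$ with an inclusion-minimal pocket, and let $B'$ be the subpath of $C_i$ that bounds the pocket together with $B$.

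Suppose that another of our paths meets $B'$. This path avoids $B$, so it must later leave $C_i$ at an inner vertex of $B'$. If it enters the pocket, it forms an inner bump with a smaller pocket. If it leaves on the outer side, it forms an outer bump, because it has yet to reach $C_\lambda$. Both are impossible. So $B'$ avoids the other paths. We can therefore replace $B$ by $B'$ and shorten the resulting walk to a path. This reduces the number of edges outside the cycles, a contradiction.
\end{claimproof}

Divide the cycles into $\kappa+\kappa'+2$ groups of $2p$ consecutive cycles, numbered from the outside. Let $N_j$ be the closed annulus between the first and the last cycle of the $j$th group. These annuli are disjoint. The $p$th cycle of the group is the {\em middle cycle} of $N_j$. Exactly $q$ of its inward edges lie on rails; let $\Phi_j$ be the set of all its other inward edges. We will return one of the sets $\Phi_j$, so the bound on the number of disjoint paths will hold.

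Let $G$ be any graph with the same edges incident with $W(\Delta_1)$ as $P$. The {\em critical} vertices of a model $\Theta$ in $G$ are its branch vertices, its vertices in $A$, and all neighbors of these vertices in $\Theta$. There are at most $\kappa$ of them.

\begin{claim}\label{cl:comb}
If $W(N_j)$ contains no critical vertex of $\Theta$, then $G-\widehat\Phi_j$ has a model of the same pattern.
\end{claim}
\begin{claimproof}
Delete $A$ and the branch vertices from $G$. The rest of $\Theta$ is a linkage with at most $\kappa$ paths, all of whose ends are critical. Delete its one-vertex paths from $G$ as well. No deleted vertex lies in $W(N_j)$.

For each flap $x$ in $N_j$, replace $W_x$ by the single vertex $x$, adjacent to the remaining vertices of $N_D(x)$. A path of the linkage that meets $W_x$ has no end there, so it uses two of the at most three vertices of $N_D(x)$. Hence at most one path meets $W_x$. We replace its part between the first and the last visit to $W_x$ by $x$.

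By (N1) and (L1)--(L3), the resulting graph consists of the part of $D$ drawn in $N_j$ and two disjoint graphs attached to the two boundary cycles. Apply the edge form of Fact~\ref{fact:comb}. We get a linkage with the same pairs of ends that avoids $\Phi_j$. By (L2), each passage through a flap $x$ can be expanded to a path through one component of $P[W_x]$. Finally, restore the deleted vertices of $\Theta$ with their edges in $\Theta$. These edges have only critical ends, so they are not in $\widehat\Phi_j$. This gives the required model.
\end{claimproof}

Fix $j\le\kappa+1$. Let $T_j$ consist of $A$ and the plain ends of the $q$ inward edges of the middle cycle of $N_j$ that lie on rails. Then $|T_j|\le2q+\alpha$. Let $U_j$ be the union of the sets $W_x$ over the nodes $x$ strictly inside this middle cycle, minus $T_j$. Let $P_j$ be formed by the edges of $P-\widehat\Phi_j$ incident with $U_j$. Each of the $q$ edges has a plain end, since flaps are not adjacent. Together with (L1) and (L3), this gives $V(P_j)\subseteq U_j\cup T_j$.

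For each $j\le\kappa+1$ and each trace in the folio of $(P_j,T_j)$, store one realization. {\em Mark} the vertices that represent the vertices of the trace, and their neighbors in the realization. At most $\kappa'$ vertices are marked in total. So there is an index $i>\kappa+1$ such that $W(N_i)$ contains no marked vertex. We return $\Phi=\Phi_i$. Note that this choice does not depend on $G$.

It remains to prove that $W(\Delta_1)$ shields $\widehat\Phi_i$. Suppose $G$ has a model of a pattern with no root in $W(\Delta_1)$. For some $j\le\kappa+1$, the set $W(N_j)$ contains no critical vertex of this model. By Claim~\ref{cl:comb}, there is a model in $G-\widehat\Phi_j$. In this graph, $P_j$ meets the other edges and the roots only in $T_j$. By the exchange argument, we can replace the part of the model in $P_j$ by a stored realization. In the new model, every edge incident with $U_j$ belongs to this realization, so every critical vertex in $U_j$ is marked. As $W(N_i)\subseteq U_j$, the set $W(N_i)$ contains no critical vertex. A second application of Claim~\ref{cl:comb} gives a model in $G-\widehat\Phi_i$.
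\end{proof}

\section{Sampling a separator}\label{sec:separator}

We now prove the separator lemma. It is the only place where we make random choices.

\begin{lemma}\label{lem:separator}
Given a $K_h$-minor-free graph $P$, a set $T$ of $t\ge1$ terminals, and an integer $s$ with $1\le s\le t$, one can sample in polynomial time a set $\Gamma$ of edges and sets $\Omega,Y$ of vertices such that always:
\begin{itemize}
\item $\Omega\subseteq V(P)\setminus T$, and $\Omega$ shields $\Gamma$ in $P$; and
\item $|Y|=\Oh(s+t/s)$, and every component of $P-\Gamma-Y$ has at most $t/2$ terminals.
\end{itemize}
Moreover, each fixed vertex belongs to $\Omega$ with probability at most $2/s$.
\end{lemma}

\begin{proof}
By adding isolated vertices, we may assume that $T\subseteq V(P)$. Take the layout of Lemma~\ref{lem:layout}, and let $g$ be the Euler genus of $\Sigma$.

\subparagraph*{Levels.} Extend $D$ to a triangulation of $\Sigma$ by adding vertices and edges. Then subdivide every added edge, and put in every face a new vertex adjacent to its whole boundary. In the resulting triangulation $M$, the graph $D$ is an induced subgraph, and every triangular face has a corner outside $D$. We keep the word {\em node} for the vertices of $D$. If $D'$ is an induced subgraph of $D$, then every face of $M$ and every edge of $M$ not in $D'$ has a vertex outside $D'$. Consequently,
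\begin{equation}\label{eq:faces}
\parbox{0.85\textwidth}{two vertices of $M-V(D')$ lie in the same face of $D'$ if and only if they are connected in $M-V(D')$.}
\end{equation}

Give each node $x$ the weight $|W_x\cap T|$, and give all other vertices weight $0$. Fix a vertex $o$ of $M$. Let $\ell(v)$ be the minimum number of nodes on a path from $o$ to $v$ in $M$, and take a corresponding shortest-path tree rooted at $o$. Along a root path, $\ell$ increases by one at each node and is otherwise constant. Apply Fact~\ref{fact:cotree}, and add to $\Lambda_0$ the root paths of all hubs. Thus $\Lambda_0$ is a union of $c=\Oh(1)$ root paths.

We flatten the peaks of $\ell$ that are not reached by $\Lambda_0$. Define the {\em level} of a vertex $v$ by
\[
\pi(v)=\max\Big\{\min_{u\in V(Q)}\ell(u)\ \Big|\ Q\text{ is a path in $M$ from $v$ to $\Lambda_0$}\Big\}.
\]
Clearly $\pi\le\ell$, with equality on $\Lambda_0$. For a path $Q$ between $u$ and $v$ we have $\pi(v)\ge\min(\pi(u),\min_Q\ell)$. It follows that $\pi$ is nondecreasing along root paths. It also follows that each of $\ell$ and $\pi$ changes by at most one along an edge, and by at most $j$ along a path with at most $j$ nodes.

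\begin{claim}\label{cl:levels}
The following holds in $M$ for every integer $i$.
\begin{itemize}
\item[(a)] The set $\{\pi<i\}$ is empty, or it is connected and contains $o$.
\item[(b)] The set $\{\pi\ge i\}$ has at most $c$ components, and each of them meets $\Lambda_0$.
\item[(c)] If $uv$ is an edge with $\pi(u)<i\le\pi(v)$, then $v$ is joined to $\Lambda_0$ by a path on which $\ell=\pi=i$.
\end{itemize}
\end{claim}
\begin{claimproof}
Part (a) follows from monotonicity along root paths. For (b), a path witnessing $\pi(v)\ge i$ lies entirely in $\{\pi\ge i\}$. So each component meets $\Lambda_0$, and then it contains the far end of one of the $c$ root paths.

For (c), we have $\ell(u)<i$, as otherwise $\pi(u)\ge i$. Hence $\ell(v)=\pi(v)=i$. The same holds for the upper end of every edge of the cut between $\{\pi<i\}$ and $\{\pi\ge i\}$. Each face of $M$ has zero or two edges in this cut, so the dual edges form disjoint simple closed curves. Consider the curve that crosses $uv$. The upper ends of consecutive edges crossed by it are equal or adjacent. Thus it suffices to show that one of these upper ends lies in $\Lambda_0$.

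Suppose not. Then the curve avoids the connected graph $M[\Lambda_0]$, which contains $\Xi$. So the curve bounds a disc in the plane $\Sigma\setminus\Xi$, and this disc avoids $\Lambda_0$. One of $u$ and $v$ lies in the disc. But by (a) and (b), each of them is joined to $\Lambda_0$ by a path with no edge in the cut. This is a contradiction.
\end{claimproof}

\subparagraph*{Pits.} Let $\Lambda\supseteq\Lambda_0$ be a connected set of vertices of $M$. The {\em depth} of a vertex $v$ is the minimum number of nodes outside $\Lambda$ on a path from $v$ to $\Lambda$ in $M$. Take $\lambda$ and $q$ from Lemma~\ref{lem:thin}. A {\em pit} is a component of the subgraph of $M$ induced by the vertices of depth greater than $\lambda+1$.

\begin{claim}\label{cl:pits}
In polynomial time one can find a set $\Phi$ of edges between regular nodes such that $W(V(D)\setminus\Lambda)$ shields $\widehat\Phi$ in $P$, and each pit is joined to $\Lambda$ by at most $q$ disjoint paths of $D-\Phi$.
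\end{claim}
\begin{claimproof}
For $j\ge1$, let $D_j$ be the subgraph of $D$ induced by the nodes of depth at least $j$. Let $O_j$ be the face of $D_j$ that contains the connected set $\Lambda$. The graph $D_j$ is drawn in the plane $\Sigma\setminus\Xi$, where $O_j$ corresponds to its outer face. By~\eqref{eq:faces}, the vertices of $M$ in $O_j$ are exactly those of depth less than $j$. The nodes on the boundary of $O_j$ are the nodes of $D_j$ that have a neighbor in $O_j$ in the graph $M$. These are exactly the nodes of depth $j$.

Take a vertex $v$ of a pit, and let $2\le j\le\lambda+1$. Then $v$ is not in the closure of $O_j$. Hence the boundary of $O_j$ contains a cycle $C_j$ that encloses $v$ in the plane. The nodes of $C_j$ have depth $j$, and the nodes strictly inside it have greater depth. So $C_2,\ldots,C_{\lambda+1}$ are disjoint and nested in this order. The whole pit lies inside $C_{\lambda+1}$, and $\Lambda$ lies outside $C_2$.

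These cycles form a nest. Condition (N1) holds because hubs and their neighbors have depth at most $1$. A path violating (N2) at $C_j$ would lie in $D_j$, outside $C_j$. Together with one arc of $C_j$ it would enclose the other arc, which is impossible since $C_j$ lies on the boundary of $O_j$.

Compute such a nest for every pit. Then apply Lemma~\ref{lem:thin} to the nests one after another, each time deleting the returned edges from the layout and the corresponding edges from $P$. Every deleted edge joins nodes of different depths, so it lies on none of the chosen cycles. Thus the remaining nests are still nests. Let $\Phi$ be the set of all edges deleted from $D$. Shielding follows from (S1) and (S2). The bound on disjoint paths holds because a path from a pit to $\Lambda$ meets every cycle of the nest of that pit.
\end{claimproof}

\subparagraph*{Cutting a band.} Let $w=\lambda+2$. For an integer $i$, the {\em band} $S_i$ is the set of vertices with levels in $[i-w,i+w]$. Let $t_i$ be its weight. Let $S_i^<$ and $S_i^>$ be the sets of vertices with levels below and above this interval.

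\begin{claim}\label{cl:band}
In polynomial time one can find a set $\Phi_i$ of edges between regular nodes and a set $Z_i$ of $\Oh(t_i+1)$ nodes such that $W(S_i)\setminus T$ shields $\widehat\Phi_i$ in $P$, and $Z_i$ meets every $S_i^<$--$S_i^>$ path in $D-\Phi_i$.
\end{claim}
\begin{claimproof}
Let $\Lambda$ be the union of $\Lambda_0$, $S_i^<$, $S_i^>$, and the root paths of the nodes of $S_i$ with positive weight. By Claim~\ref{cl:levels}, this set is connected. Take $\Phi_i$ from Claim~\ref{cl:pits}. Since $W(V(D)\setminus\Lambda)\subseteq W(S_i)\setminus T$, the shielding condition holds. By Menger's theorem, it remains to show that every family $\Qc$ of disjoint $S_i^<$--$S_i^>$ paths in $D-\Phi_i$ has size $\Oh(t_i+1)$. At the cost of a factor $c$, we may assume that all these paths end in the same component $U$ of $M[S_i^>]$. Their interiors are nonempty and lie in $S_i$.

Call two paths of $\Qc$ {\em neighbors} if they are joined by a path of $M[S_i]$ whose inner vertices lie on no path of $\Qc$. Suppose that $Q\in\Qc$ has $j$ neighbors. Then $M$ has a $K_{3,j}$ minor. Three of its branch sets are $S_i^<$, $U$, and the interior of $Q$ together with the inner vertices of the joining paths. The other branch sets are the interiors of the neighbors. By Euler's formula, $j\le2g+2$.

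We now assign a label to each $Q\in\Qc$. The path $Q$ has an edge $uv$ with $\pi(u)<i\le\pi(v)$. Starting at $v$, follow the path of Claim~\ref{cl:levels}(c) up to its first vertex $z$ of depth at most $\lambda+1$. The vertices before $z$, if any, lie in a single pit, so they meet at most $q$ paths of $\Qc$. From $z$, follow a path witnessing its depth up to the first vertex $y\in\Lambda$. This second part has at most $\lambda+2=w$ nodes. As $\ell(z)=\pi(z)=i$, the whole walk lies in $S_i$, and $|\ell(y)-i|\le w$. The walk meets at most $q+w$ paths of $\Qc$.

Since $y\in\Lambda\cap S_i$, it lies on one of the at most $c+t_i$ root paths used to define $\Lambda$. We label $Q$ with this root path and the number $\ell(y)$. There are at most $(c+t_i)(2w+1)$ labels.

Suppose two paths have the same label, and their walks end at $y$ and $y'$. On the segment of the root path between $y$ and $y'$, the function $\ell$ is constant, so the segment has at most one node. By monotonicity of $\pi$, it lies in $S_i$. Hence the two paths are joined by a walk in $M[S_i]$ that meets at most $2(q+w)+1$ paths of $\Qc$. So their distance in the neighbor relation is at most $2(q+w)$. As this relation has degree at most $2g+2$, each label is used at most $(2g+3)^{2(q+w)}=\Oh(1)$ times.
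\end{claimproof}

\subparagraph*{Sampling.} Choose an integer $\mu$ such that $\{\pi<\mu\}$ and $\{\pi>\mu\}$ each have weight at most $t/2$. For $j=1,\ldots,s$, consider the two bands with centers $\mu\pm j(2w+1)$. These $2s$ bands are disjoint. Hence for at least $s/2$ values of $j$, the two bands have total weight at most $2t/s$. Choose one such $j$ uniformly at random, and let $a<b$ be the two centers. Apply Claim~\ref{cl:band} to both bands, and put
\begin{gather*}
\Phi=\Phi_a\cup\Phi_b,\qquad \Gamma=\widehat\Phi,\qquad \Omega=W(S_a\cup S_b)\setminus T,\\
Z=Z_a\cup Z_b\cup\{x\in\Lambda_0\cap V(D)\mid a-w\le\pi(x)\le b+w\},\qquad Y=A\cup\bigcup_{x\in Z}\beta(x).
\end{gather*}
Since $W(S_a)$ and $W(S_b)$ are disjoint, (S1) and (S2) show that $\Omega$ shields $\Gamma$. A fixed vertex lies in $\Omega$ for at most one value of $j$, which gives the probability bound. Each of the $c$ root paths of $\Lambda_0$ has at most one node on each level, so $|Y|=\Oh(s+t/s)$.

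Finally, consider a component of $D-\Phi-Z$. If it meets $S_a^<$, then it avoids $S_a^>$, so all its levels are at most $a+w<\mu$. Similarly, if it meets $S_b^>$, then all its levels exceed $\mu$. In the remaining case all its levels lie in $[a-w,b+w]$, so it avoids $\Lambda_0$. In each case its weight is at most $t/2$. By Lemma~\ref{lem:layout}, every component of $P-\Gamma-Y$ has at most $t/2$ terminals.
\end{proof}

\section{Dynamic kernel}\label{sec:kernel}

In this section we apply Lemma~\ref{lem:separator} recursively, and keep the recursion tree balanced by partial rebuilding~\cite{Ove83}. From now on, $r$ is an integer that exceeds a sufficiently large constant.

\begin{lemma}\label{lem:kernel}
There is a randomized data structure $\mathsf{Kernel}[r]$ that stores a $K_h$-minor-free graph $P$ with at most $r$ edges and a set $T$ of terminals, with the following operations:
\begin{itemize}
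\item $\oper{initialize}(P,T)$, where $T\subseteq V(P)$;
\item $\oper{addTerminal}(v)$: adds a vertex $v\in V(P)$ to $T$;
\item $\oper{deleteEdge}(uv)$: deletes from $P$ an edge with $u,v\in T$.
\end{itemize}
It maintains a graph $K\equiv_T P$ with $\Oh(|T|+1)$ edges, each vertex of which is fresh or belongs to $V(P)$. Every operation takes time $r^{\Oh(1)}$. For every fixed sequence of $N$ operations after the initialization, the expected total recourse is $\Oh(N\log^3 r)$.
\end{lemma}

\begin{proof}
The data structure stores a binary tree of {\em cells}. A cell $a$ holds a graph $P_a$ and a set $T_a$, and the root holds $P$ and $T$. Let $t_a$ be the size that $T_a$ had when $a$ was built. An inner cell $a$, with children $b$ and $b'$, also holds sets $\Gamma_a,\Omega_a,Y_a$ and satisfies the following invariants:
\begin{itemize}
\item[(I1)] $\Omega_a$ shields $\Gamma_a$ in $P_a$, and $\Omega_a\cap T_a=\emptyset$;
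\item[(I2)] $P_a-\Gamma_a$ is the edge-disjoint union of $P_b$ and $P_{b'}$, and $V(P_b)\cap V(P_{b'})\subseteq Y_a$;
\item[(I3)] $(T_a\cup Y_a)\cap V(P_b)\subseteq T_b$, and likewise for $b'$.
\end{itemize}
A leaf $a$ has $|T_a|\le\tau$, for a constant $\tau$ fixed below. It holds a graph $K_a\equiv_{T_a}P_a$ given by Fact~\ref{fact:rep}. For an inner cell $a$, let $K_a=K_b\cup K_{b'}$. By induction, using (S3) and then~\eqref{eq:replace} twice,
\[
P_a\ \equiv_{T_a}\ P_b\cup P_{b'}\ \equiv_{T_a}\ K_b\cup P_{b'}\ \equiv_{T_a}\ K_a.
\]
The output $K$ is the graph $K_a$ of the root.

\subparagraph*{Initialization.} We build the root by the following recursive procedure. If $t_a\le\tau$, then $a$ is a leaf. Otherwise, apply Lemma~\ref{lem:separator} to $(P_a,T_a)$ with $s=\lceil t_a/\log^2t_a\rceil$, using new random choices. We get $\Gamma_a,\Omega_a,Y_a$ with $|Y_a|=\Oh(t_a/\log^2t_a)$. We fix $\tau\ge2$ so large that this implies $|Y_a|\le t_a/12$.

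Each component of $P_a-\Gamma_a-Y_a$ has at most $t_a/2$ terminals, so the components can be divided into two groups with at most $2t_a/3$ terminals each. Let $P_b$ consist of the edges of $P_a-\Gamma_a$ with an end in the first group, and let $P_{b'}$ consist of the others. Define $T_b$ and $T_{b'}$ by equality in (I3), and build both children. Note that
\begin{equation}\label{eq:split}
|T_b|,|T_{b'}|\le 3t_a/4\qquad\text{and}\qquad |T_b|+|T_{b'}|\le t_a+2|Y_a|.
\end{equation}

\subparagraph*{Update.} To perform $\oper{addTerminal}(v)$, we send $v$ to the root. A cell $a$ that receives $v$ does nothing if $v\in T_a$. Otherwise it adds $v$ to $T_a$; we call this an {\em arrival} at $a$. We then discard $a$ with its subtree, and build a new cell from $(P_a,T_a)$ in its place, in each of the following cases:
\begin{itemize}
\item[(1)] $a$ is a leaf;
\item[(2)] $a$ has had more than $t_a/8$ arrivals;
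\item[(3)] $v\in\Omega_a$.
\end{itemize}
Otherwise $a$ sends $v$ to each child $b$ with $v\in V(P_b)$. This preserves the invariants. If $v$ lies in both children, then $v\in Y_a$ and it is already a terminal of both. Hence the arrivals of one operation lie on a single downward path.

Now consider $\oper{deleteEdge}(uv)$. By (I3), every cell $a$ with $uv\in E(P_a)$ has $u,v\in T_a$. So if $a$ is an inner cell, then $u,v\notin\Omega_a$ and $uv\notin\Gamma_a$. These cells therefore form a path from the root to a leaf. We delete the edge in all of them and recompute the graph $K_a$ of the leaf. Invariant (I1) is preserved by (S1), and the recourse is $\Oh(1)$.

\begin{claim}\label{cl:size}
At all times, the tree has depth $\Oh(\log r)$, and the subtree of each cell $a$ has $\Oh(|T_a|+1)$ leaves.
\end{claim}
\begin{claimproof}
Let $a$ be an inner cell with children $b,b'$. Each arrival at $a$ adds at most one terminal to the children, and rebuilding a child does not change its terminal set. By~\eqref{eq:split} and rule (2), we have $t_b\le|T_b|\le7t_a/8$, and the same holds for $b'$. As $|T|\le2r$, the depth is $\Oh(\log r)$. Moreover,
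\[
(|T_b|+1)+(|T_{b'}|+1)\le|T_a|+2|Y_a|+2\le(|T_a|+1)\cdot\big(1+\Oh(1/\log^2t_a)\big).
\]
On any downward path, the numbers $t_a$ of the inner cells exceed $\tau$ and decrease geometrically. So the sum of the values $1/\log^2t_a$ on this path is at most $\sum_{j\ge0}(\log\tau+j\log\frac87)^{-2}=\Oh(1)$, and the product of the factors above is $\Oh(1)$. By induction, the sum of $|T_e|+1$ over the leaves $e$ below $a$ is at most $|T_a|+1$ times the largest such product.
\end{claimproof}

Thus $\|K_a\|=\Oh(|T_a|+1)$, and rebuilding $a$ has recourse $\Oh(|T_a|+1)$. The tree has $\Oh(r)$ cells, so every operation takes time $r^{\Oh(1)}$.

\subparagraph*{Recourse.} Rule (1) costs $\Oh(1)$ per operation. Rule (2) costs $\Oh(1)$ per arrival at the discarded cell. It remains to analyze rule (3).

Consider an inner cell $a$, and condition on all random choices made before $\Omega_a$ is sampled. These include the choices of all ancestors of $a$. The behavior of the ancestors does not depend on $\Omega_a$. So the conditioning determines the sequence $v_1,\ldots,v_j$ of arrivals that $a$ would have if rule (3) were not applied to it. This sequence ends when rule (2) applies to $a$, an ancestor is rebuilt, or the operations end.

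Let $\rho=2/s=\Oh(\log^2t_a/t_a)$, where $s$ is the value used to build $a$, and let $j'=\min(j,\lceil1/(2\rho)\rceil)$. By Lemma~\ref{lem:separator}, rule (3) applies to $a$ with probability at most $\min(1,\rho j)\le2\rho j'$. On the other hand, for each $i\le j'$ the arrival of $v_i$ takes place with probability at least $1-(i-1)\rho\ge1/2$. So the expected number of arrivals at $a$ is at least $j'/2$. Hence the expected recourse of rule (3) at $a$ is at most
\[
\Oh(t_a)\cdot4\rho\cdot\mathbb{E}[\text{arrivals at }a]=\Oh(\log^2r)\cdot\mathbb{E}[\text{arrivals at }a].
\]
We sum this over all cells ever built. By Claim~\ref{cl:size}, there are $\Oh(N\log r)$ arrivals in total, so the expected recourse is $\Oh(N\log^3r)$.
\end{proof}

\section{Compressing the whole graph}\label{sec:hierarchy}

Next we run one kernel on each piece of a division of the graph. The division is obtained in the usual way~\cite{Fre87}.

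\begin{lemma}\label{lem:division}
Let $G$ be a $K_h$-minor-free graph with at most $m$ edges, where $m\ge r$. In time $m\cdot(\log m)^{\Oh(1)}$ one can partition the edges of $G$ into pieces $P_i$ with at most $r$ edges each, so that $\sum_i(|\partial P_i|+1)=\Oh(m/r^{1/3})$. Here $\partial P_i$ is the set of vertices that $P_i$ shares with other pieces.
\end{lemma}

\begin{proof}
Start with a single piece. While some piece has $m'>r$ edges, subdivide each of its edges once, give weight $1$ to the new vertices and weight $0$ to the old ones, and apply Fact~\ref{fact:rw}. Split the piece according to whether the subdividing vertex of an edge lies in $X$. The two parts share $\Oh(m'^{2/3})$ vertices. As $r$ is large, each part has between $m'/4$ and $3m'/4$ edges. So the recursion has depth $\Oh(\log m)$ and ends with $\Oh(m/r)$ pieces.

The sum $\sum_i|\partial P_i|$ is at most twice the total number of shared vertices over all splits. For each split, charge $\Oh(m'^{-1/3})$ to every edge of the piece being split. The values $m'$ seen by one edge exceed $r$ and decrease geometrically, so this edge is charged $\Oh(r^{-1/3})$ in total.
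\end{proof}

\begin{lemma}\label{lem:compress}
For $m\ge r$, there is a randomized data structure $\mathsf{Compress}[m,r]$ that stores a graph $G$ and a set $R$ of at most $k$ vertices, both initially empty, with the following operations:
\begin{itemize}
\item $\oper{insert}(uv)$ and $\oper{delete}(uv)$, under the promise that $G$ remains $K_h$-minor-free and has at most $m$ edges;
\item $\oper{setRoots}(R')$: replaces $R$ by a set $R'$ of at most $k$ vertices.
\end{itemize}
It maintains a graph $G'\equiv_R G$ with $\Oh(m/r^{1/3})$ edges. Every fixed sequence of $N$ operations takes time $N\cdot(r\log m)^{\Oh(1)}$ and has expected total recourse $\Oh(N\log^3r)$.
\end{lemma}

\begin{proof}
The data structure stores:
\begin{itemize}
\item a partition of the edges of $G$ into pieces $P_i$ and a graph $L$ of {\em loose} edges;
\item for each piece, an instance of $\mathsf{Kernel}[r]$ on $(P_i,T_i)$, with output $K_i$;
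\item a dictionary that gives the piece of each vertex in $\bigcup_i(V(P_i)\setminus T_i)$.
\end{itemize}
We keep the invariant that $T_i$ contains every vertex of $P_i$ that lies in $R$, in $L$, or in another piece. Fresh vertices come from a pool of names reserved for this data structure. The output is $G'=L\cup\bigcup_iK_i$. Applying~\eqref{eq:replace} to one piece at a time gives $G'\equiv_R G$.

\subparagraph*{Update.} To {\em expose} a vertex $v$, we call $\oper{addTerminal}(v)$ on the piece with $v\in V(P_i)\setminus T_i$, if there is one. By the invariant, there is at most one such piece. To insert $uv$, we expose $u$ and $v$ and add the edge to $L$. To delete $uv$, we expose $u$ and $v$, and then remove the edge from $L$ or call $\oper{deleteEdge}(uv)$ on its piece. To set the roots, we expose each of them. So every operation makes $\Oh(1)$ calls to the kernels.

\subparagraph*{Restart.} Initially there are no pieces. After every $\lceil m/r^{1/3}\rceil$ operations, we compute new pieces by Lemma~\ref{lem:division}, make $L$ empty, and initialize new kernels with $T_i=\partial P_i\cup(R\cap V(P_i))$.

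Between restarts, both $\|L\|$ and $\sum_i(|T_i|+1)$ remain $\Oh(m/r^{1/3})$, and hence so does $\|G'\|$. A restart has recourse $\Oh(m/r^{1/3})$ and takes time $m\cdot(r\log m)^{\Oh(1)}$. We charge both costs to the preceding $\lceil m/r^{1/3}\rceil$ operations. The divisions and the calls to the kernels are determined by the input sequence. So Lemma~\ref{lem:kernel} bounds the expected recourse of these calls by $\Oh(N\log^3r)$.
\end{proof}

The graph shrinks by a factor polynomial in $r$, while the number of operations grows only by a factor polylogarithmic in $r$. This allows us to iterate.

\begin{lemma}\label{lem:promise}
There is a randomized data structure that stores an initially edgeless graph $G$ on $n$ vertices, under edge insertions and deletions that keep it $K_h$-minor-free. Given a pattern $(H,R)$, it decides whether $G$ contains it. The answers are always correct, and every fixed sequence of $N\ge1$ updates and queries takes expected time $N\cdot\subpoly$.
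\end{lemma}

\begin{proof}
Let $m_j=n^2/r^{j/4}$, and let $d$ be the first index with $m_d\le r$. Then $d=\Oh(\log n/\log r)$. We maintain graphs $G=G_0,G_1,\ldots,G_d$, where $G_{j+1}$ is the output of $\mathsf{Compress}[m_j,r]$ run on $G_j$. All instances have the same set of roots and make independent random choices. After each operation on $G_j$, we pass the net changes of $G_{j+1}$ to the next instance, with deletions before insertions.

We check the promises by induction on $j$. As $r$ is large, $\|G_{j+1}\|=\Oh(m_j/r^{1/3})$ is at most $m_{j+1}$. The graphs $G_j$ and $G_{j+1}$ contain the same patterns without roots, so $G_{j+1}$ is $K_h$-minor-free. Every intermediate graph seen by the next instance is a subgraph of the old or the new $G_{j+1}$, so it has both properties too.

\subparagraph*{Queries.} Given $(H,R)$, we call $\oper{setRoots}(R)$ on all instances in order. Then $G\equiv_R G_d$. Since $\|G_d\|\le r$, we can test the pattern in $G_d$ in time $r^{\Oh(1)}$.

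\subparagraph*{Running time.} Let $N_j$ be the number of operations on $G_j$. The sequence of these operations depends only on the input and on the random choices of the earlier instances. Conditioning on it and applying Lemma~\ref{lem:compress}, we get $\mathbb{E}N_{j+1}\le\gamma\log^3r\cdot\mathbb{E}N_j$ for a constant $\gamma$. So the expected total time is at most
\[
N\cdot(\gamma\log^3r)^d\cdot(r\log n)^{\Oh(1)}
=N\cdot2^{\Oh\left(\frac{\log n\,\log\log r}{\log r}+\log r+\log\log n\right)}.
\]
It remains to choose $r$ with $\log r=\Theta(\sqrt{\log n\log\log n})$.
\end{proof}

The structure theorem and the {\sc Disjoint Paths} algorithm are applied only to graphs with at most $r$ edges. If one is content with update time $\Oh(n^\varepsilon)$ for a fixed $\varepsilon>0$, then $r$ can be a constant, and both algorithms can be replaced by exhaustive search.

\section{Removing the promise}\label{sec:promise}

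It remains to handle graphs with large clique minors. We restate the main theorem and complete its proof.

\begin{mainthm}
\maintext
\end{mainthm}

\begin{proof}
By~\cite{RS20}, the class $\Cc$ is defined by a finite set $\mathcal F$ of excluded minors. We may assume that each of them has a vertex. For a graph $F$, let $F^+$ be obtained by adding a vertex adjacent to all other vertices. Then $F$ is a minor of $G$ if and only if $F^+$ is a minor of $G^+$. One direction is clear. For the other, discard the branch set that contains the added vertex of $G^+$, if there is one. What remains is a minor of $G$, and deleting any one vertex from $F^+$ leaves a graph that contains $F$ as a subgraph.

Choose $h\ge5$ with $K_{h-2}\notin\Cc$, and choose $k\ge2h^2$ with $k\ge4\|F^+\|$ for all $F\in\mathcal F$. The graphs $F^+$ have no isolated vertices. So we can decide whether $G\in\Cc$ by testing $\Oh(1)$ patterns in $G^+$.

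The data structure stores:
\begin{itemize}
\item a spanning subgraph $G_\circ$ of $G$ that belongs to $\Cc$;
\item the set $E(G)\setminus E(G_\circ)$ of {\em pending} edges;
\item an instance of the data structure of Lemma~\ref{lem:promise} on $G_\circ^+$.
\end{itemize}

\subparagraph*{Initialization.} We insert the $n$ edges at the added vertex and test whether the edgeless $n$-vertex graph is in $\Cc$. If it is not, then the answer is always negative, and nothing needs to be maintained.

\subparagraph*{Update.} An inserted edge becomes pending. A deleted edge is removed from the pending set or from $G_\circ$. Then, while there is a pending edge $e$, we move it to $G_\circ$ and test whether $G_\circ\in\Cc$. If the test fails, we move $e$ back and stop.

If no pending edge remains, then $G=G_\circ\in\Cc$. Otherwise we have just found a subgraph of $G$ outside $\Cc$, so $G\notin\Cc$. Adding one edge to a graph of $\Cc$ gives a $K_{h-1}$-minor-free graph. Hence $G_\circ^+$ is $K_h$-minor-free even during the tests, as Lemma~\ref{lem:promise} requires.

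Each update causes at most one failed test, and each insertion accounts for at most one successful test. So the inner data structure receives $\Oh(n+N)$ operations. Its answers are always correct, so these operations do not depend on the random choices. The time bound follows from Lemma~\ref{lem:promise}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:paths}]
An instance of {\sc Disjoint Paths} is the pattern formed by the edges $s_it_i$, with all vertices as roots. We run a second copy of the data structure of Lemma~\ref{lem:promise} on $G_\circ$, with a large enough bound on the size of patterns. Whenever $G\in\Cc$ we have $G=G_\circ$, so this copy answers the query.
\end{proof}

The same argument answers queries for any rooted topological minor of bounded size without isolated vertices.

\section{Conclusions}

We have shown that every minor-closed property, and {\sc Planarization} in particular, can be maintained in subpolynomial expected amortized time. The constants come from graph minor theory, and we have not tried to estimate them. Three questions remain open.
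\begin{itemize}
\item Is there a deterministic data structure with a similar update time? We use randomness only to choose the two bands in Lemma~\ref{lem:separator}. An adversary who knows them can force a rebuild with every new terminal. One way around this would be to repair a band locally.
\item Is polylogarithmic update time possible? Our bound comes from multiplying the recourse over the levels of the hierarchy. Even constant recourse in Lemma~\ref{lem:kernel} would only improve it to $2^{\Oh(\sqrt{\log n})}$.
\item Does the method extend to problems that are not minor-closed, such as planarization by $k$ edge deletions or having crossing number at most $k$? The main missing ingredient is an analogue of Lemma~\ref{lem:thin} for these problems.
\end{itemize}

\end{document}
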